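\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
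\newcommand{\bi}{\mathbf{i}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\bg}{(\!(}
\newcommand{\jg}{)\!)}
\newcommand{\bs}{[\![}
\newcommand{\js}{]\!]}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}
\title{Exactness and nonvanishing of the generalized Montr\'eal functor for unramified $\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L/\Qp$ be unramified of degree $f$, and let $\pi$ be an admissible smooth mod $p$ representation of $\GL_2(L)$ with a central character. We assume that the Serre weights in the socle of $\pi$ are sufficiently generic, and nothing about the size or the origin of $\pi$. We show that Breuil's generalized Montr\'eal functor $D^\vee_\xi$ is exact on the subquotients of $\pi$, and that the dimension of $D^\vee_\xi(\pi)$ is at least the length of the socle. In particular, the functor is faithful on these representations and does not vanish on any supersingular one among them. For irreducible $\pi$ we recover the Gelfand--Kirillov dimension from the growth of a natural filtration on the Galois representation attached to $D^\vee_\xi(\pi)$. It follows that $D^\vee_\xi(\pi)$ is finite dimensional if and only if $\pi$ has Gelfand--Kirillov dimension $f$.
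\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Notations}

Let $L$ be the unramified extension of $\Qp$ of degree $f$, with ring of integers $\mathcal O_L$ and residue field $\mathbb F_q$. All representations are over a finite field $k$ containing $\mathbb F_q$. For $j\in\mathbb Z/f$ let $\kappa_j\colon\mathcal O_L\to\mathbb F_q\to k$ be the map $a\mapsto \bar a^{p^j}$.

Put $G:=\GL_2(L)$, $K:=\GL_2(\mathcal O_L)$ and $K_n:=1+p^nM_2(\mathcal O_L)$. Let $B$ be the upper triangular Borel subgroup, $I\leq K$ the corresponding Iwahori subgroup, $I_1$ its pro-$p$ Sylow subgroup, and $Z_1$ the group of scalar matrices in $K_1$. Let $\cT$ be the group of diagonal matrices with Teichm\"uller entries, and let $\alpha_j$ be its character $\diag(a,d)\mapsto\kappa_j(a/d)$. We write
\[
u(b):=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad s:=\begin{pmatrix}p&0\\0&1\end{pmatrix},\quad w:=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad \Pi:=ws .
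\]
The element $\Pi$ normalizes $I$, $I_1$ and $\cT$. Put $N_0:=u(\mathcal O_L)$ and $N_n:=s^nN_0s^{-n}$. Let $\ell\colon N_0\to\Zp$ be given by the trace of $L/\Qp$, and let $H_0$ be its kernel. We identify $k\bs N_0/H_0\js$ with $k\bs X\js$, where $X=[1]-1$. Put $\xi(a):=\diag(a,1)$ and $\Gamma:=\xi(\Zp^\times)$.

Let $\Lambda:=k\bs I_1/Z_1\js$, with maximal ideal $\fm$, and let $\fn\subset\Lambda$ be the ideal generated by the $g-1$ for $g\in K_1$. The dual $\pi^\vee=\Hom_k(\pi,k)$ of a smooth representation carries the contragredient action. If $\pi\ne0$ is admissible and has a central character, then $\pi^\vee$ is a finitely generated $\Lambda$-module. The Gelfand--Kirillov dimension $\dim_G\pi$ is the integer with $\dim_k\pi^\vee/\fm^n\pi^\vee\asymp n^{\dim_G\pi}$. Here $\asymp$ means that for large $n$ the ratio of the two sides lies between two positive constants.

A Serre weight, that is, an irreducible representation of $K$, is a twist of $\bigotimes_j(\operatorname{Sym}^{r_j}k^2)^{\kappa_j}$ with $0\le r_j\le p-1$. We call it \emph{generic} if
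\begin{equation}\label{generic}
40f^3\leq r_j\leq p-2-40f^3\qquad\text{for all }j .
\end{equation}
A smooth representation $\pi$ of $G$ is called \emph{generic} if it is admissible, has a central character, and every Serre weight in $\soc_K\pi$ is generic. For fixed $f$ the proportion of generic weights tends to $1$ as $p$ grows. We have not tried to optimize the constant. Throughout we put
\[
R:=15f^3,\qquad \rho:=20f^3,
\]
and assume $p\geq4\rho+2$, since otherwise there are no generic weights.

\subsection{General overview}

Colmez's Montr\'eal functor \cite{C} attaches \'etale $(\varphi,\Gamma)$-modules to mod $p$ representations of $\GL_2(\Qp)$. On admissible representations of finite length it is exact, it vanishes only on finite dimensional representations, and its values are finite dimensional. These properties rest on the classification and the finite presentation of the supersingular representations of $\GL_2(\Qp)$. For $L\neq\Qp$ no classification is known, and supersingular representations are not finitely presented (see \cite{BP} and the introduction of \cite{BHHMS2}).

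Following work of Schneider and Vign\'eras \cite{SV}, Breuil \cite{B} defined a generalization $D^\vee_\xi$ for split groups with connected centre over any finite extension of $\Qp$. In our case it is as follows. For a smooth representation $\pi$ of $B$, the space $\pi^{H_0}$ is a module over $k\bs X\js[F]$, where $F(m):=\sum_{u\in H_0/sH_0s^{-1}}usm$. Let $\mathcal M(\pi^{H_0})$ be the set of $\Gamma$-stable finitely generated submodules $E$ such that $E^\vee$ is finitely generated over $k\bs X\js$. For such an $E$ the space $E^\vee[1/X]$ is an \'etale $(\varphi,\Gamma)$-module whose operator $\psi$ is dual to $F$. One puts
\[
D^\vee_\xi(\pi):=\varprojlim_{E\in\mathcal M(\pi^{H_0})}E^\vee[1/X].
\]
This functor is right exact (Prop.\ 2.7 in \cite{B}).

The definition leaves three questions open: is $D^\vee_\xi$ exact on admissible representations, when is it nonzero, and when is it finite dimensional? Breuil answered them for finite length representations built from principal series. Erd\'elyi and Z\'abr\'adi \cite{EZ}, working with split groups over $\Qp$, described $D^\vee_\xi$ as a pseudocompact completion of a module obtained from that of \cite{SV}. They showed that it is not exact on all smooth representations of the Borel subgroup, and suggested that it might be exact under finiteness conditions. Their map from $\pi^\vee$ to the sections of a sheaf on the flag variety is shown to be nonzero under the hypothesis $D^\vee_\xi(\pi)\neq0$.

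For supersingular representations of $\GL_2(L)$ the closest earlier work is that of Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS1,BHHMS2}. They introduced an ideal $J$ of $\gr_\fm\Lambda$ and the category $\mathcal C$ of those $\pi$ for which a power of $J$ kills $\gr_\fm\pi^\vee$. Its objects have Gelfand--Kirillov dimension at most $f$; see \cite{Zh} for a matching lower bound. Using a multivariable module $D_A(\pi)$, they proved that $D^\vee_\xi$ is exact and finite dimensional on $\mathcal C$. They also proved that it is nonzero when $\pi^{I_1}\subset\pi^{K_1}$ is a sum of copies of the diagram attached to a generic semisimple Galois representation. Both hypotheses hold for suitable Hecke eigenspaces in spaces of automorphic forms, where they are verified by patching. The local constructions of Breuil and Pa\v sk\=unas \cite{BP} control the socle of $\pi$, but neither $\pi^{K_1}$ nor $\gr_\fm\pi^\vee$. Even for supersingular $\pi$ in $\mathcal C$, the nonvanishing of $D_A(\pi)$ appears as a hypothesis in Prop.\ 2.3.1 of \cite{local}.

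\subsection{Summary of our results}

We answer the three questions for all generic representations of $\GL_2(L)$.

\begin{main}\label{A}
Let $0\to\pi'\to\pi\to\pi''\to0$ be an exact sequence of smooth representations of $B$. Assume that
\begin{itemize}
\item[(a)] it is a sequence of representations of $G$, and $\pi$ is a subquotient of a generic representation; or that
\item[(b)] $\pi'$ is the restriction of a generic representation of $G$.
\end{itemize}
Then the sequence $0\to D^\vee_\xi(\pi'')\to D^\vee_\xi(\pi)\to D^\vee_\xi(\pi')\to0$ is exact.
\end{main}

\begin{main}\label{Bthm}
If $\pi$ is generic, then $\dim_{k\bg X\jg}D^\vee_\xi(\pi)\geq\operatorname{length}(\soc_K\pi)$. The functor $D^\vee_\xi$ is faithful on generic representations.
\end{main}

The bound is attained by generic principal series, and by the Hecke eigenspaces of \cite{BHHMS2} whose weights satisfy \eqref{generic}.

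Let $\V(\pi)$ be the representation of $\operatorname{Gal}(\overline{\mathbb Q}_p/\Qp)$ attached to $D^\vee_\xi(\pi)$ by Fontaine's contravariant functor. It is a union of finite dimensional representations. In section \ref{solutions} we identify its underlying space with a space of functionals on $\pi^\vee$. The decay of these functionals along the $\fm$-adic filtration defines an exhaustive increasing filtration $\V_n(\pi)$, functorial in $\pi$.

\begin{main}\label{Cthm}
If $\pi$ is irreducible and generic, then $\dim_k\V_n(\pi)\asymp n^{\dim_G\pi-f}$. In particular, $D^\vee_\xi(\pi)$ is finite dimensional if and only if $\dim_G\pi=f$.
\end{main}

The proofs are local. By \cite{BP}, a generic $\pi$ embeds into a representation $\Omega$ of $G$ that is injective over $K/Z_1$. Suppose for a moment that $\Omega$ came from completed cohomology. Then $M=\Omega^\vee$ would be a family of small representations over a Hecke algebra, and the powers of the maximal ideal would cut $D^\vee_\xi(\Omega)$ into finite dimensional pieces. A general $\Omega$ comes with no Hecke operators. In section \ref{projective} we replace them by $2f$ endomorphisms of $M$ that commute with $K$ only. They are provided by a result of Hu and Wang \cite{HW}. Genericity forces the filtration that they define to be preserved by $\Pi$ up to a small error, however $\Pi$ acts.

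In section \ref{HN} we remove this error. We pass to a variant $\hM$ of $D_A(\Omega)$, which is a Banach module of infinite rank. The linearization $\beta$ of $s^{-1}$ is nearly block diagonal on $\hM$, and the main estimate (Prop.\ \ref{blocks}) bounds the inverses of all its diagonal blocks at once. A fixed point argument, in the spirit of Katz's Hodge--Newton decomposition \cite{Ka}, then gives submodules $\cK_m\subset\hM$ that are exactly $\beta$-stable. The quotients $\hM/\cK_m$ are \'etale of finite rank, and $\beta$ contracts $\cK_m$ more and more strongly as $m$ grows (Thm.\ \ref{filtration}). The three theorems are deduced from this in section \ref{proofs}.

The ring $A$, the map $\beta$ and the ideal $J$ come from \cite{BHHMS1,BHHMS2}. Our argument uses both the genericity and the structure of $\Lambda$ in an essential way. We prove nothing for ramified $L$ or for groups of higher rank.

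\section{Breuil's functor as a space of solutions}\label{solutions}

\subsection{A Frobenius equation}

Let $C$ be the completed algebraic closure of $\mathbb F_p\bg X\jg$, with the valuation $v(X)=1$. The ring $C_k:=k\otimes_{\mathbb F_p}C$ is a finite product of copies of $C$. We equip it with the minimum $v$ of the valuations of the coordinates, and with $\varphi:=1\otimes\mathrm{Frob}_p$. Note that $1-\varphi$ is surjective on $C_k$. For a finite dimensional \'etale $\varphi$-module $D$ over $k\bg X\jg$ put $V(D):=\Hom_{k\bg X\jg,\varphi}(D,C_k)$. By \cite{F} the functor $V$ is exact, and
\begin{equation}\label{fontaine}
C_k\otimes_kV(D)\cong\Hom_{k\bg X\jg}(D,C_k).
\end{equation}

For $u\in N_0$ put $\theta(u):=(1+X)^{\ell(u)}$. Let $\pi$ be a smooth representation of $B$. Denote by $\W(\pi)$ the space of continuous $k$-linear maps $\lambda\colon\pi^\vee\to C_k$ with $\lambda(u\mu)=\theta(u)\lambda(\mu)$ for all $u\in N_0$. It is complete for $v(\lambda):=\min_\mu v(\lambda(\mu))$. The formula
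\[
(\Phi\lambda)(\mu):=\sum_{u\in N_0/N_1}\theta(u)\,\varphi\big(\lambda(s^{-1}u^{-1}\mu)\big)
\]
does not depend on the choice of representatives. It defines a $\varphi$-semilinear operator on $\W(\pi)$ with $v(\Phi\lambda)\geq pv(\lambda)$. We call the elements of
\[
\V(\pi):=\W(\pi)^{\Phi=1}
\]
\emph{solutions}. The functors $\W$ and $\V$ are covariant and left exact. The following is a form of the universal property of $D^\vee_\xi$ (compare \cite{B} and section 2.2 of \cite{EZ}).

\begin{pro}\label{sol}
There is a natural isomorphism $\V(\pi)\cong\varinjlim_{E\in\mathcal M(\pi^{H_0})}V(E^\vee[1/X])$.
\end{pro}
\begin{proof}
Every $\lambda\in\W(\pi)$ factors through $(\pi^{H_0})^\vee$. If $\psi$ denotes the dual of $F$, the equation $\Phi\lambda=\lambda$ becomes
\begin{equation}\label{psieq}
\lambda(\mu)=\sum_{i=0}^{p-1}(1+X)^i\varphi\Big(\lambda\big(\psi((1+X)^{-i}\mu)\big)\Big).
\end{equation}
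Hence the right hand side of the proposition embeds into $\V(\pi)$.

Conversely, let $\lambda$ be a solution. Its image $D_0\subset C_k$ is a compact $k\bs X\js$-module, so $D_0\subset\sum_{i=1}^nkc_i+\{v\geq1\}$ for some $c_1,\dots,c_n$. From $\lambda=\Phi^m\lambda$ we get
\[
D_0\subset\sum_{i=1}^nk\bs X\js\varphi^m(c_i)+\{v\geq p^m\}\qquad\text{for all }m.
\]
Given $d_0,\dots,d_n\in D_0$, we can therefore find $a_i\in k\bs X\js$, not all divisible by $X$, with $v(\sum a_id_i)\geq p^m$. Letting $m\to\infty$ and using compactness, we see that the $d_i$ are linearly dependent. So $D:=D_0[1/X]$ is finite dimensional, and $D_0$ is a lattice in it.

By \eqref{psieq}, the image of $k\bg X\jg\otimes_\varphi D\to C_k$ contains $D$. Comparing dimensions, this map is an isomorphism onto $D$. Thus $D$ is an \'etale $\varphi$-module, and \eqref{psieq} says that $\lambda\psi=\psi\lambda$. Hence $E_0:=D_0^\vee$ is a $k\bs X\js[F]$-submodule of $\pi^{H_0}$.

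Choose $c\ge0$ such that $\varphi(X^iD_0)\subset X^{i+1}D_0$ for all $i\geq c$. Suppose that $d\in D_0$ is orthogonal to the submodule generated by the finite set $E_0[X^c]$. Then $\psi^m((1+X)^{-i}d)\in X^cD_0$ for all $m$ and $i$. So $d\in X^{c+m}D_0$ for all $m$, and $d=0$. Thus $E_0$ is finitely generated. By smoothness it has only finitely many $\Gamma$-translates, and their sum $E$ lies in $\mathcal M(\pi^{H_0})$. The map $E^\vee[1/X]\to D$ induced by $\lambda$ is linear and commutes with $\psi$, so it commutes with $\varphi$.
\end{proof}

We record three consequences of Prop.\ \ref{sol} and \eqref{fontaine}. First, $\dim_k\V(\pi)=\dim_{k\bg X\jg}D^\vee_\xi(\pi)$ in $\mathbb N\cup\{\infty\}$. Second, $C_k\otimes_k\V(\pi)\to\W(\pi)$ is injective. Third, solutions separate the points of $D^\vee_\xi(\pi)$. As $D^\vee_\xi$ is right exact, Theorem \ref{A} will therefore follow from the surjectivity of $\V(\pi)\to\V(\pi'')$.

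\subsection{The level of a solution}

Put $A^+:=k\bs N_0\js$, with maximal ideal $\fa$, and
\[
x_j:=\sum_{a\in\mathbb F_q^\times}\kappa_j([a])^{-1}u([a]),\qquad y_j:=\Pi x_j\Pi^{-1},\qquad h_j:=x_jy_j-y_jx_j .
\]
These are $\cT$-eigenvectors with characters $\alpha_j$, $\alpha_j^{-1}$ and $1$. We have $A^+=k\bs x_0,\dots,x_{f-1}\js$ and $y_j,h_j\in\fn$. Conjugation by $s$ is the endomorphism $\varphi$ of $A^+$ with $\varphi(x_j)=x_{j-1}^p$. The map $\ell\colon A^+\to k\bs X\js$ commutes with $\varphi$ and satisfies $\ell(x_j)\equiv-X\pmod{X^2}$.

Let $U$ be the enveloping algebra of the direct sum of $f$ Heisenberg Lie algebras. It has generators $\bar x_j,\bar y_j$ of degree $1$ and $\bar h_j$ of degree $2$, which commute except that $[\bar x_j,\bar y_j]=\bar h_j$. By \S5.3 of \cite{BHHMS1} we have $\gr_\fm\Lambda\cong U$. So the ordered monomials $x^\ba y^\bb h^\bc$, for $\ba,\bb,\bc\in\mathbb N^f$, form a topological basis of $\Lambda$. Those with $|\ba|+|\bb|+2|\bc|\geq n$ form a topological basis of $\fm^n$. Here $|\cdot|$ is the sum of the entries.

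Let $\pi$ be a smooth representation of $G$ with a central character. The subspace $\fn^j\pi^\vee$ is $K$-stable and $s^{-1}K_1s\subset I_1$. Hence
\begin{equation}\label{contract}
s^{-1}u^{-1}\fn^j\pi^\vee\subset\fm^j\pi^\vee\qquad(u\in N_0).
\end{equation}
We define the space of solutions of \emph{level} at most $n$ by
\[
\V_n(\pi):=\{\lambda\in\V(\pi)\mid v(\lambda(\fm^j\pi^\vee))\geq j-n\text{ for all }j\geq0\}.
\]
The last step of the next proof is a super-H\"older estimate in the sense of \cite{BR}.

\begin{lem}\label{level}
We have $\V(\pi)=\bigcup_n\V_n(\pi)$. If $\lambda\in\V_n(\pi)$, then $v(\lambda(\fn^j\pi^\vee))\geq p(j-n)$ for all $j\ge0$.
\end{lem}
\begin{proof}
The second claim follows from $\lambda=\Phi\lambda$ and \eqref{contract}. For the first, say that $\lambda$ has $\fm$-rate $c$ if $v(\lambda(\fm^j\pi^\vee))-cj$ is bounded below, and define $\fn$-rates in the same way. By \eqref{contract}, $\fm$-rate $c$ implies $\fn$-rate $pc$. By the description of $\fm^j$ in terms of monomials, $\fn$-rate $c$ implies $\fm$-rate $\min(1,c/2)$. As $p>2$, it suffices to find some positive $\fn$-rate.

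By continuity there is an $i\ge1$ with $v(\lambda((g-1)\pi^\vee))\geq1$ for all $g\in K_i$. We have $s^{-n}u^{-1}K_{i+n}us^n\subset K_i$ for $u\in N_0$. So $\lambda=\Phi^n\lambda$ gives $v(\lambda((g-1)\pi^\vee))\geq p^n$ for all $g\in K_{i+n}$. The group $K_1/Z_1$ is uniform of dimension $3f$, so the ideal generated by these $g-1$ contains $\fn^j$ for $j=3fp^{i+n}$. This gives a positive $\fn$-rate.
\end{proof}

\section{Projective modules with generic cosocle}\label{projective}

\subsection{A weighted filtration on $\Lambda$}

We need the relations of $U$ to hold in $\Lambda$ to high order. We write $\log$ for the logarithm series truncated after its term of degree $p-1$.

\begin{lem}\label{lazard}
There is an isomorphism $\Lambda/\fm^p\cong U/U_{\geq p}$ sending $x_j,y_j,h_j$ to $\bar x_j,\bar y_j,\bar h_j$. There are $c_j\in k^\times$ with $\log u(b)\equiv\sum_jc_j\kappa_j(b)x_j\pmod{\fa^p}$ for all $b\in\mathcal O_L$.
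\end{lem}
\begin{proof}
The quotient of $I_1/Z_1$ by its $p$th powers is the Heisenberg group over $\mathbb F_q$. It has exponent $p$ and class $2$, so it is an $\mathbb F_p$-Lie algebra $\mathfrak l$ with the group law $a+b+\frac12[a,b]$. The enveloping algebra of $k\otimes\mathfrak l$ is $U$. The truncated exponential gives a $\cT$-equivariant surjection $\Lambda/\fm^p\to U/U_{\geq p}$, which is bijective by a dimension count.

It maps $A^+$ into the polynomials in the $\bar x_i$. By the uniqueness of $p$-adic digits, $\bar x_j$ is the only monomial in these variables that has degree less than $p$ and character $\alpha_j$. So $x_j$ goes to a nonzero multiple of $\bar x_j$, and likewise for $y_j$. Rescaling the generators of $U$ gives the first claim. The second holds because $\log u(b)$ is sent to the element of $\mathfrak l$ that corresponds to $u(b)$.
\end{proof}

Give $x_j$, $y_j$, $h_j$ the \emph{weights} $1$, $\rho-1$, $\rho$. Let $F^n\Lambda$ be the closed span of all words of weight at least $n$ in these elements. This is a ring filtration, and
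\begin{equation}\label{compare}
\fm^n\subset F^n\Lambda\subset\fm^{\lceil n/\rho\rceil}.
\end{equation}
As $p>2\rho$, Lemma \ref{lazard} shows that $\gr_F\Lambda$ is a quotient of $U$. So $F^n\Lambda$ is topologically spanned by the ordered monomials of weight at least $n$. These are part of a topological basis, whence $\gr_F\Lambda=U$. From now on $\gr$ and the word \emph{symbol} refer to this filtration. We write $v$ for the associated valuation on $\Lambda$ and on finite free $\Lambda$-modules. Note that $\Lambda=A^++F^{\rho-1}\Lambda$.

Let $t_1,\dots,t_{2f}$ be the elements $x_jy_j$ and $h_j$, and let $\mathfrak t$ be their $k$-span. Their symbols $\bar t_i$ commute with each other. The left ideal $J=\sum U\bar t_i$ is two-sided, and so is
\[
\fJ:=\Lambda\mathfrak t+\fm^{2\rho}\subset F^\rho\Lambda
\]
by Lemma \ref{lazard}. Conjugation by $\Pi$ exchanges $x_j$ and $y_j$, so it preserves $\mathfrak t$ and $\fJ$. For $\bi\in\mathbb N^{2f}$ let $t^\bi$ be the ordered monomial.

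\begin{lem}\label{Jpowers}
For all $d\geq0$ we have $\fJ^d\subset\sum_{|\bi|=d}A^+t^\bi+F^{\rho d+\rho-1}\Lambda$.
\end{lem}
\begin{proof}
For $d\le1$ this follows from $\Lambda=A^++F^{\rho-1}\Lambda$ and \eqref{compare}. It remains to rewrite a product of $d$ elements of $A^+\mathfrak t$. By Lemma \ref{lazard} we have $\mathfrak tA^+\subset A^+\mathfrak t+\fm^p$ and $[t_i,t_j]\in\fm^p$. So we can move the coefficients to the left and order the $t_i$, with an error in $F^{\rho(d-2)+p}\Lambda$. This suffices, as $p\geq3\rho$.
\end{proof}

The following elementary fact is the source of all our uses of genericity:
\begin{equation}\label{digits}
\text{if }\ \textstyle\prod_j\alpha_j^{n_j}=1\ \text{ and }\ |n_j|\leq p-2\ \text{ for all }j,\ \text{ then all }n_j\text{ vanish.}
\end{equation}
It shows that the $\cT$-invariant monomials of degree less than $2\rho$ are of the form $x^\ba y^\ba h^\bc$. Hence every $\cT$-invariant $a\in\fm$ lies in $\fJ$, and there is a unique $\operatorname{lin}(a)\in\mathfrak t$ with
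\begin{equation}\label{lin}
a\equiv\operatorname{lin}(a)\pmod{\fm^3\cap F^{2\rho}\Lambda}.
\end{equation}

\subsection{Substitutes for Hecke operators}

Let $\tau$ be a generic Serre weight with parameters $r_j$, and let $P$ be its projective envelope over $k\bs K/Z_1\js$. Let $\chi_\tau$ be the character of $\tau^{I_1}$. By Frobenius reciprocity, the multiplicity of a character $\chi$ of $I$ in $P/\fm P$ equals that of $\tau$ in $\Ind_I^K\chi$. By \S\S2--4 of \cite{BP}, the characters that occur are
\begin{equation}\label{characters}
\chi_\tau\prod_{j\in S}\alpha_j^{p-1-r_j}\qquad(S\subset\mathbb Z/f),
\end{equation}
each of them once. So $P$ has a $\Lambda$-basis of $2^f$ eigenvectors $e_\chi$ for $\cT$. By \eqref{generic} and \eqref{digits}, the ratio of two different characters \eqref{characters} is not of the form $\prod\alpha_j^{n_j}$ with all $|n_j|<2\rho$. Thus every $\chi$-eigenvector of $P$ lies in $\Lambda^{\cT}e_\chi+\fm^{2\rho}P$.

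The ring $\End_K(P)$ is local with residue field $k$. Let $\mathfrak r$ be its radical. An element $z\in\mathfrak r$ is nilpotent on $P/\fm P$, so
\begin{equation}\label{zdiag}
ze_\chi\equiv a_\chi(z)e_\chi\pmod{\fm^{2\rho}P}\qquad\text{with }a_\chi(z)\in\fm^{\cT}.
\end{equation}
In particular $zP\subset\fJ P$. Put $L_\chi(z):=\operatorname{lin}(a_\chi(z))$.

\begin{lem}\label{hecke}
There are $z_1,\dots,z_{2f}\in\mathfrak r$ such that $L_\chi(z_1),\dots,L_\chi(z_{2f})$ is a basis of $\mathfrak t$ for each character $\chi$ in \eqref{characters}.
\end{lem}
\begin{proof}
Let $\overline W_\chi$ be the quotient of $\Lambda e_\chi/\fm^3e_\chi$ by the sum of all characters different from $\chi$ in $\fm^2e_\chi/\fm^3e_\chi$. We use the following result of Hu and Wang (Prop.\ 3.10(i) in \cite{HW}): if $\chi$ is $2$-generic and $\tau$ is a constituent of $\Ind_I^K\chi$, then there is a $K$-equivariant map $P\to\Ind_I^K\overline W_\chi$ whose cokernel does not have $\tau$ as a constituent. Here $2$-generic means that $\chi$ is the character of the $I_1$-invariants of a Serre weight with all parameters in $[2,p-4]$. This holds for the characters \eqref{characters}.

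As $P$ is projective, this map generates $\Hom_K(P,\Ind_I^K\overline W_\chi)=\Hom_I(P,\overline W_\chi)$ over $\End_K(P)$. Let $\phi\colon P\to\overline W_\chi$ be the generator. Evaluation at $e_\chi$ maps $\Hom_I(P,\overline W_\chi)$ onto the $\chi$-eigenspace of $\overline W_\chi$, which has dimension $2f+1$. For $z\in\mathfrak r$ we have $\phi(ze_\chi)=L_\chi(z)\phi(e_\chi)$. Therefore $L_\chi\colon\mathfrak r\to\mathfrak t$ is surjective.

We now choose the $z_i$ one at a time. At each step we have to avoid $2^f$ proper subspaces of $\mathfrak r$, which is possible since $|k|>2^f$.
\end{proof}

\section{A Hodge--Newton filtration}\label{HN}

In this section $\Omega$ is a generic representation of $G$ that is injective as a smooth representation of $K/Z_1$, and $M:=\Omega^\vee$. The dual of a generic weight is generic. So $M$ is a finite direct sum of $K$-modules $P$ as above, and we fix such a decomposition. Let $\mathcal E$ be the union of the bases $\{e_\chi\}$. Let $z_1,\dots,z_{2f}\in\End_K(M)$ act on each summand as in Lemma \ref{hecke}, and let $z^\bi$ denote their ordered monomials. We do not claim that the $z_i$ commute with each other or with $\Pi$.

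\subsection{The completed localization}

We have $z^\bi M\subset\fJ^{|\bi|}M$. By \eqref{lin} and \eqref{zdiag}, the symbol of $z^\bi e_\chi$ is obtained by applying to $e_\chi$ the corresponding monomial in the symbols of the $L_\chi(z_i)$. So for each $d$, the symbols of the two families $z^\bi e$ and $t^\bi e$, with $|\bi|=d$ and $e\in\mathcal E$, are bases of the same $k$-vector space. Lemma \ref{Jpowers} expresses the first family in terms of the second modulo $F^{\rho d+\rho-1}M$. The matrix has entries in $A^+$ and is invertible modulo $\fa$, hence invertible. Therefore
\begin{equation}\label{JM}
\fJ^dM\subset\sum_{|\bi|=d,\ e\in\mathcal E}A^+z^\bi e+F^{\rho d+\rho-1}M .
\end{equation}

Put $\mathbf x:=\prod_jx_j$. Let $A$ and $\hM$ be the completions of $A^+[1/\mathbf x]$ and $A^+[1/\mathbf x]\otimes_{A^+}M$ with respect to $v$. The ring $A$ is a noetherian domain, as $\gr A=k[\bar x_j^{\pm1}]$. The maps $\varphi$ and $\ell$ extend to $\varphi\colon A\to A$ and $\ell\colon A\to k\bg X\jg$. The ring $A$ is free of rank $q$ over $\varphi(A)$, with basis the $x^\ba$ for $\ba\in[0,p-1]^f$.

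The monomials in the $\bar t_i$ are a basis of $U[1/\bar{\mathbf x}]$ over $\gr A$. Hence the elements $x_0^{-\rho|\bi|}z^\bi e$ form an orthonormal basis of $\hM$. That is, every element is uniquely a combination of them with coefficients in $A$ tending to $0$, and its valuation is the least valuation of a coefficient. So we have an orthogonal decomposition
\[
\hM=\widehat{\bigoplus_{d\geq0}}\,\hM_d,\qquad\hM_d:=\bigoplus_{|\bi|=d,\ e\in\mathcal E}Az^\bi e .
\]
We give $\varphi^*\hM:=A\otimes_{\varphi,A}\hM$ the valuation for which the pullback of this basis is orthonormal. Then
\begin{equation}\label{pullval}
v\Big(\sum_{\ba\in[0,p-1]^f}x^\ba\otimes\mu_\ba\Big)=\min_\ba\big(|\ba|+pv(\mu_\ba)\big).
\end{equation}
For an $A$-linear map $T$ between such modules, $v(T)\geq c$ means that $v(T\mu)\geq v(\mu)+c$ for all $\mu$.

Consider the $A^+$-linear map
\[
\beta\colon M\to A^+\otimes_{\varphi,A^+}M,\qquad\beta(\mu):=\sum_{u\in N_0/N_1}u\otimes s^{-1}u^{-1}\mu .
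\]
By \eqref{contract} we have $v(\beta(x^\ba y^\bb h^\bc e))\geq|\ba|+p(|\bb|+|\bc|)$. So $\beta$ extends to an $A$-linear map $\hM\to\varphi^*\hM$ with $v(\beta)\geq0$.

Put $\tilde e:=\Pi^{-1}e$ and $\tilde z_i:=\Pi^{-1}z_i\Pi$. The $\tilde e$ form another $\Lambda$-basis of $M$. The $\tilde z_i$ are $\Lambda$-linear with $\tilde z_iM\subset\fJ M$, so $v(\tilde z_i)\geq\rho$. Since $s^{-1}=\Pi^{-1}w$ and $z_i$ commutes with $K$, we have
\begin{equation}\label{intertwine}
\beta\circ z^\bi=(1\otimes\tilde z^\bi)\circ\beta .
\end{equation}

\subsection{Inverting the diagonal blocks}

The next lemma is where the action of $\diag(1+p\mathcal O_L,1)$ enters. It acts on the image of $\beta$ through differential operators, and these allow us to isolate a single monomial.

\begin{lem}\label{invert}
For each $e\in\mathcal E$ there is a $\mu_e\in\hM_0$ with $v(\mu_e)\geq-Rp$ and $v(\beta(\mu_e)-1\otimes\tilde e)>0$.
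\end{lem}
\begin{proof}
Let $P$ be the summand containing $e$. Then $\beta(P)\subset A^+\otimes\Pi^{-1}P$. Let $E$ be the $k$-span of the basis vectors $\tilde e_\chi$ of $\Pi^{-1}P$. Modulo elements of valuation at least $p(\rho-1)$, the module $A^+\otimes\Pi^{-1}P$ becomes
\[
\big(A^+/\fa^{p(\rho-1)}\big)\otimes_kE .
\]
Let $S$ be the image of $\beta(P)$ in it. This is an $A^+$-submodule.

\emph{Step 1.} Put $\vartheta_j:=x_j\,\partial/\partial x_j$. We claim that $S$ is stable under the operators $\mathbf x^p\vartheta_j$, acting on the coefficients.

For $\gamma=\diag(1+pa,1)$ we have $\beta\gamma=(\gamma\otimes\gamma)\beta$, where $\gamma$ acts on $A^+$ by conjugation. The element $\gamma-1\in\fm$ is $\cT$-invariant, so it lies in $F^\rho\Lambda$. Hence $S$ is stable under the action of $\gamma$ on the coefficients. This action sends $u(b)$ to $u(pab)u(b)$, and it fixes $u(pab)$ modulo $\fa^{p^2}$. Applying $\varphi$ to the congruence of Lemma \ref{lazard}, we find
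\[
(\log\gamma)(u(b))\equiv\log(u(pab))\,u(b)\equiv\sum_jc_j\kappa_j(a)\varphi(x_j)\,\delta_j(u(b))\pmod{\fa^{p^2}},
\]
where $\delta_j$ is the continuous derivation of $A^+$ with $\delta_j(u(b))=\kappa_j(b)u(b)$. Letting $a$ vary, we see that $S$ is stable under each $\varphi(x_j)\delta_j$. Since $\delta_j(x_i)$ is congruent modulo $\fa$ to $-1$ for $i=j$ and to $0$ otherwise, the $\delta_j$ are a basis of the continuous derivations of $A^+$. As $\varphi(x_j)$ divides $\mathbf x^p$, the claim follows.

The element $\mathbf x^p$ commutes with all derivations. So $S$ is stable under $\mathbf x^{pn}\Psi(\vartheta_0,\dots,\vartheta_{f-1})$ for every polynomial $\Psi$ over $k$ of degree at most $n$.

\emph{Step 2.} For $\mu\in P$, write the image of $\beta(\mu)$ in $S$ as $\sum_\ba x^\ba\otimes c_\ba(\mu)$. We claim that the vectors $c_\ba(\mu)$ span $E$, when $\ba$ runs through $[0,p-1]^f$ and $\mu$ through the $\cT$-eigenvectors of $P$.

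Indeed, these vectors are the coordinates of the image of $\beta(\mu)$ in $k[N_0/N_1]\otimes_k(\Pi^{-1}P/\fm\Pi^{-1}P)$. In the basis of group elements, the coefficient of $1$ is the class of $\Pi^{-1}w\mu$. This class is arbitrary, and $P$ is the sum of its eigenspaces.

\emph{Step 3.} Fix an eigenvector $\mu$ and an $\ba\in[0,p-1]^f$ with $c_\ba(\mu)\neq0$. Consider the exponents $\ba'\neq\ba$ with $c_{\ba'}(\mu)\neq0$ and $|\ba'|\leq|\ba|$. None of them is congruent to $\ba$ modulo $p$. Comparing $\cT$-characters by means of \eqref{characters}, we get
\[
a'_j-a_j=\epsilon_j(p-1-r_j)+pl_j-l_{j-1}\qquad\text{with }\epsilon_j\in\{0,\pm1\},\ l_j\in\mathbb Z .
\]
Here $|a'_j-a_j|\leq f(p-1)$. Looking at a $j$ for which $|l_j|$ is maximal, we find that all $|l_j|\leq f+1$. So $a'_j-a_j$ lies in one of at most $3(2f+3)$ classes modulo $p$, of which at most $6f+8$ are nonzero. Taking a product of linear factors, we obtain a polynomial $\Psi$ of degree $n\leq f(6f+8)\leq14f^2$ with $\Psi(\ba)=1$ and $\Psi(\ba')=0$ for all these $\ba'$. By Step 1, $S$ contains an element
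\[
\mathbf x^{pn}\big(x^\ba\otimes c_\ba(\mu)+\text{terms of degree greater than }|\ba|\big).
\]
The monomial $\mathbf x^{pn}x^\ba$ has degree at most $Rp<p(\rho-1)$. Dividing by it, we obtain $\mu'\in\hM$ with $v(\mu')\geq-Rp$ and $v(\beta(\mu')-1\otimes c_\ba(\mu))>0$.

\emph{Step 4.} By Step 2, a $k$-linear combination of such elements $\mu'$ satisfies the two required inequalities. By \eqref{intertwine}, $\beta$ raises valuations on $\hM_d$ by at least $(p-1)\rho d$, and $(p-1)\rho>Rp$. So we may discard the components in $\hM_d$ for $d\geq1$.
\end{proof}

Let $\Delta$ be the endomorphism of $\hM$ that acts on $\hM_d$ as the scalar $x_0^{(p-1)\rho d}$.

\begin{pro}\label{blocks}
We have $\beta=(\Theta^0+\Theta^1)\circ\Delta$, where $\Theta^0,\Theta^1\colon\hM\to\varphi^*\hM$ are $A$-linear, $\Theta^0$ maps each $\hM_d$ isomorphically onto $\varphi^*\hM_d$, and
\[
v(\Theta^0)\geq0,\qquad v\big((\Theta^0)^{-1}\big)\geq-Rp,\qquad v(\Theta^1)\geq p(\rho-1).
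\]
\end{pro}
\begin{proof}
Let $\beta_d\colon\hM_d\to\varphi^*\hM_d$ be the diagonal block of $\beta$. Define $\Theta^0$ and $\Theta^1$ on $\hM_d$ by $\Theta^0\Delta=\beta_d$ and $\Theta^1\Delta=\beta-\beta_d$. For $|\bi|=d$ we have $\beta(z^\bi e)\in A^+\otimes\fJ^dM$ by \eqref{intertwine}. Together with \eqref{JM}, this gives the bounds for $\Theta^0$ and $\Theta^1$.

The element $z^\bi\mu_e$ lies in $\hM_d$ and has valuation at least $\rho d-Rp$. By \eqref{intertwine} and Lemma \ref{invert},
\[
v\big(\beta(z^\bi\mu_e)-1\otimes\tilde z^\bi\tilde e\big)>p\rho d .
\]
Conjugating \eqref{zdiag} by $\Pi$, we see that $\tilde z_i\tilde e_\chi$ has the same symbol as $(\Pi^{-1}L_\chi(z_i)\Pi)\tilde e_\chi$. For each $\chi$ the elements $\Pi^{-1}L_\chi(z_i)\Pi$ form a basis of $\mathfrak t$. So the symbols of the $\tilde z^\bi\tilde e$ with $|\bi|=d$ form a basis of $\gr\hM_d$. It follows that the $\beta_d(z^\bi\mu_e)$ form an orthogonal basis of $\varphi^*\hM_d$, each of valuation $p\rho d$.

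Thus $\beta_d$ is a surjection between free modules of the same finite rank. It is bijective, and $v(\beta_d^{-1})\geq-(p-1)\rho d-Rp$.
\end{proof}

\subsection{\'Etale quotients of finite rank}

For $m\geq1$ put $\cD_m:=\bigoplus_{d<m}\hM_d$, let $\hM_{\geq m}$ be the closed sum of the remaining $\hM_d$, and set
\begin{equation}\label{cm}
b_m:=\rho(m-1)+\frac{Rp}{p-1}<\rho m-2f-1 .
\end{equation}

\begin{thm}\label{filtration}
For each $m\geq1$ there is an $A$-linear map $\eta\colon\hM_{\geq m}\to\cD_m$ with $v(\eta)>0$, whose graph $\cK_m\subset\hM$ has the following properties.
\begin{enumerate}
\item We have $\beta(\cK_m)\subset\varphi^*\cK_m$, and $v(\beta(\kappa))\geq v(\kappa)+(p-1)\rho m$ for all $\kappa\in\cK_m$.
\item The map $\bar\beta\colon\cD_m\to\varphi^*\cD_m$ induced on $\cD_m\cong\hM/\cK_m$ is bijective. The resulting \'etale Frobenius $\varphi(\mu):=\bar\beta^{-1}(1\otimes\mu)$ on $\cD_m$ satisfies
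\begin{equation}\label{height}
v(\varphi(\mu))-b_m\geq p\,(v(\mu)-b_m).
\end{equation}
\end{enumerate}
\end{thm}
\begin{proof}
Write $\Theta^0+\Theta^1$ as a block matrix $(\Theta_{ij})$ with respect to $\hM=\cD_m\oplus\hM_{\geq m}$. By Prop.\ \ref{blocks} all four blocks have valuation at least $0$, and $\Theta_{12},\Theta_{21}$ have valuation at least $p(\rho-1)$. As $\rho-1>R$, the block $\Theta_{11}$ is invertible with $v(\Theta_{11}^{-1})\geq-Rp$.

The map $\beta$ sends the graph of $\eta$ into the graph of $\varphi^*\eta$ if and only if
\[
\Theta_{11}\Delta\eta+\Theta_{12}\Delta=(\varphi^*\eta)(\Theta_{21}\Delta\eta+\Theta_{22}\Delta).
\]
In terms of $\zeta:=\Delta\eta$ this is the fixed point equation
\[
\zeta=\mathcal F(\zeta):=\Theta_{11}^{-1}\Big(\varphi^*(\Delta^{-1}\zeta)\,(\Theta_{21}\zeta+\Theta_{22}\Delta)-\Theta_{12}\Delta\Big).
\]
Put $\delta:=(p-1)\rho m$. We have $v(\Delta)\geq\delta$ on $\hM_{\geq m}$, and $v(\Delta^{-1})\geq(p-1)\rho-\delta$ on $\cD_m$. Suppose that $v(\zeta)\geq\delta$. Then $v(\varphi^*(\Delta^{-1}\zeta))\geq p(p-1)\rho$, and so
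\[
v(\mathcal F(\zeta))\geq\delta+p(\rho-1)-Rp\geq\delta .
\]
If moreover $v(\zeta-\zeta')\geq\delta+c$ with $c\geq0$, then
\[
v(\mathcal F(\zeta)-\mathcal F(\zeta'))\geq\delta+c+p(p-1)\rho-Rp\geq\delta+c+1 .
\]
So $\mathcal F$ is a contraction of the complete ball $v(\zeta)\geq\delta$, and has a fixed point there. The corresponding $\eta$ satisfies $v(\eta)\geq(p-1)\rho$. For $\kappa=\eta\mu+\mu$ we have $v(\kappa)=v(\mu)$ and $\Delta\kappa=\zeta\mu+\Delta\mu$. This proves 1.

The induced map is $\bar\beta=(\Theta_{11}-(\varphi^*\eta)\Theta_{21})\Delta$. It is invertible, with
\[
v(\bar\beta^{-1})\geq-Rp-(p-1)\rho(m-1)=-(p-1)b_m .
\]
This proves 2.
\end{proof}

Let $\pr_m\colon\hM\to\cD_m$ be the projection along $\cK_m$. It satisfies $v(\pr_m)\geq0$.

Let $\pi\subset\Omega$ be a subrepresentation, and put $Q:=(\Omega/\pi)^\vee\subset M$. Let $\hQ$ be the closure of $Q[1/\mathbf x]$ in $\hM$. Then $\gr\hQ=(\gr Q)[1/\bar{\mathbf x}]$ and $\beta(\hQ)\subset\varphi^*\hQ$. Put $\cQ_m:=\pr_m(\hQ)$. The argument for the next lemma is familiar from the theory of $F$-modules \cite{Ly}.

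\begin{lem}\label{summand}
The module $\cQ_m$ is an \'etale $\varphi$-submodule of $\cD_m$, and $\cD_m/\cQ_m$ is projective over $A$.
\end{lem}
\begin{proof}
The inclusion $\bar\beta(\cQ_m)\subset\varphi^*\cQ_m$ means that $\cQ_m\subset A\varphi(\cQ_m)$. The submodules $A\varphi^n(\cQ_m)$ therefore form an increasing chain, which is stationary. Its successive quotients are the pullbacks of the first one under the faithfully flat maps $\varphi^n$. So $\cQ_m=A\varphi(\cQ_m)$.

It follows that $\cD_m/\cQ_m$ is isomorphic to its pullback under $\varphi$. Each of its Fitting ideals $\mathfrak f$ thus satisfies $\mathfrak f=\varphi(\mathfrak f)A$. For $n=[k:\mathbb F_p]$ the map $\varphi^n$ is $a\mapsto a^{p^n}$, so $\mathfrak f=\mathfrak f^2$. As $A$ is a noetherian domain, $\mathfrak f$ is $0$ or $A$. Hence the module is locally free.
\end{proof}

\section{Proofs of the main results}\label{proofs}

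Let $\pi$ be generic. The formation of $\V$ and $\V_n$ commutes with finite extensions of $k$. An unramified twist of $\pi$ multiplies all solutions by a fixed unit of $k\otimes\overline{\mathbb F}_p$. So we may assume that the scalar matrix $p$ acts trivially. By Cor.\ 9.11 in \cite{BP} there is then a $G$-equivariant embedding $\pi\hookrightarrow\Omega$, where $\Omega$ has the same central character and $\Omega|_K$ is an injective envelope of $\soc_K\pi$ among smooth representations of $K/Z_1$. (For finite $k$ and a fixed central character see Cor.\ 3.8 and Remark 3.9 in \cite{Pa}.) Section \ref{HN} applies to this $\Omega$, and we keep its notation.

\subsection{Exactness}

In the next two statements $\pi$ is any subrepresentation of $\Omega$, and $Q=(\Omega/\pi)^\vee$.

\begin{lem}\label{kills}
Every $\lambda\in\V(\Omega/\pi)$ extends to a map $\hQ\to C_k$ that is $A$-linear through $\ell$ and satisfies $v(\lambda(\mu))\geq v(\mu)-c$ for some constant $c$. If $\rho m>c$, then $\lambda$ vanishes on $\hQ\cap\cK_m$. If $\pi=0$ and $\lambda$ has level at most $n$, we may take $c=pn$.
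\end{lem}
\begin{proof}
Let $\lambda$ have level at most $n$. By Lemma \ref{level}, $v(\lambda(x^\ba y^\bb h^\bc Q))\geq|\ba|+p(|\bb|+|\bc|)-pn$. So $v(\lambda(F^j\Lambda\cdot Q))\geq j-pn$. As $U$ is noetherian, $\gr Q$ is finitely generated. Lifting generators shows that $Q\cap F^jM\subset F^{j-c'}\Lambda\cdot Q$ for some $c'$, with $c'=0$ if $Q=M$. This gives the bound on $Q$ with $c=pn+c'$, and hence the extension to $\hQ$.

Let $\omega\geq-c$ be the infimum of $v(\lambda(\kappa))-v(\kappa)$ over the nonzero $\kappa\in\hQ\cap\cK_m$. For such a $\kappa$ write $\beta(\kappa)=\sum x^\ba\otimes\kappa_\ba$ as in \eqref{pullval}. All the $\kappa_\ba$ lie in $\hQ\cap\cK_m$. The equation $\Phi\lambda=\lambda$ extends by linearity and continuity, and gives $\lambda(\kappa)=\sum\ell(x^\ba)\varphi(\lambda(\kappa_\ba))$. By Thm.\ \ref{filtration} we obtain
\[
v(\lambda(\kappa))\geq v(\beta(\kappa))+p\omega\geq v(\kappa)+(p-1)\rho m+p\omega .
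\]
So either $\omega=\infty$ or $\omega\leq-\rho m$. The second case is excluded if $\rho m>c$.
\end{proof}

For an \'etale $\varphi$-module $\cD$ over $A$ we write $V(\cD):=V(k\bg X\jg\otimes_{\ell,A}\cD)$. Composition with $\pr_m$ embeds $V(\cD_m)$ into $\V(\Omega)$. More generally, it embeds
\[
\V^m(\pi):=V(\cD_m/\cQ_m)
\]
into $\V(\pi)$. We have $\V^m(\pi)=\V^m(\Omega)\cap\V(\pi)$ and $\dim_k\V^m(\pi)=\rk_A\cD_m/\cQ_m$.

For $\lambda\in\V^m(\Omega)$ and $\mu\in\cD_m$ we have $p^nv(\lambda(\mu))=v(\lambda(\varphi^n\mu))$. By \eqref{height} this is at least $p^n(v(\mu)-b_m)$ minus a constant. Letting $n\to\infty$ we get
\begin{equation}\label{size}
v(\lambda(\mu))\geq v(\mu)-b_m\qquad(\lambda\in\V^m(\Omega),\ \mu\in\hM).
\end{equation}
By \eqref{size}, \eqref{compare} and Lemma \ref{kills}, the two filtrations on $\V(\pi)$ are comparable:
\begin{equation}\label{twofilt}
\V^m(\pi)\subset\V_{\rho m}(\pi),\qquad\text{and}\qquad\V_n(\pi)\subset\V^m(\pi)\ \text{ if }\rho m>pn .
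\end{equation}

\begin{pro}\label{lift}
The map $\V(\Omega)\to\V(\Omega/\pi)$ is surjective.
\end{pro}
\begin{proof}
Let $\lambda\in\V(\Omega/\pi)$. By Lemma \ref{kills} it factors through $\cQ_m$ for large $m$. The equation $\Phi\lambda=\lambda$ says that it lies in $V(\cQ_m)$. By Lemma \ref{summand}, the inclusion $\cQ_m\subset\cD_m$ stays injective after base change along $\ell$. As $V$ is exact, $\lambda$ extends to an element of $V(\cD_m)\subset\V(\Omega)$.
\end{proof}

\begin{lem}\label{surj}
The operator $1-\Phi$ is surjective on $\W(\Omega)$.
\end{lem}
\begin{proof}
Its image contains every $\lambda$ with $v(\lambda)>0$, by the geometric series. It also contains $C_k\otimes_k\V^m(\Omega)$, since $1-\varphi$ is surjective on $C_k$. By \eqref{fontaine}, the latter space consists of all $A$-linear maps $\cD_m\to C_k$, composed with $\pr_m$.

Let $\lambda\in\W(\Omega)$. As an $A^+$-module, $M$ is the product of the modules $A^+y^\bb h^\bc e$, and $\lambda(y^\bb h^\bc e)$ tends to $0$. After changing $\lambda$ by an element of positive valuation, we may assume that it kills all but finitely many of these factors. Then $v(\lambda(\mu))\geq v(\mu)-c$ for some integer $c$, and $\lambda$ extends to $\hM$.

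The valuation of $\mu-\pr_m\mu$ is that of the component of $\mu$ in $\hM_{\geq m}$. As $M/F^{c+1}M$ is finite, for large $m$ this valuation exceeds $c$ for all $\mu\in M$. So $\lambda-\lambda\circ\pr_m$ has positive valuation in $\W(\Omega)$, while $\lambda\circ\pr_m$ lies in $C_k\otimes_k\V^m(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We have to show that $\V(\pi)\to\V(\pi'')$ is surjective.

(a) There are subrepresentations $\pi_1\subset\pi_2\subset\pi_3$ of a suitable $\Omega$ with $\pi=\pi_3/\pi_1$ and $\pi''=\pi_3/\pi_2$. By Prop.\ \ref{lift}, an element of $\V(\pi'')\subset\V(\Omega/\pi_2)$ lifts to $\V(\Omega)$. The lift has image $0$ in $\V(\Omega/\pi_3)$, so it lies in $\V(\pi_3)$. Its image in $\V(\pi)$ is the required preimage.

(b) Embed $\pi'$ into $\Omega$, and let $\tilde\pi$ be the pushout of $\Omega$ and $\pi$ over $\pi'$. The sequence $0\to\Omega\to\tilde\pi\to\pi''\to0$ splits over $N_0$, because $\Omega$ is injective over $N_0$. So it stays exact under $\W$. By Lemma \ref{surj} and the snake lemma, any $\lambda''\in\V(\pi'')$ lifts to some $\tilde\lambda\in\V(\tilde\pi)$. We have $\tilde\pi/\pi\cong\Omega/\pi'$. By Prop.\ \ref{lift} there is a $\lambda\in\V(\Omega)$ with the same image as $\tilde\lambda$ in $\V(\Omega/\pi')$. Then $\tilde\lambda-\lambda$ lies in $\V(\pi)$ and lifts $\lambda''$.
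\end{proof}

\begin{rem}
By (b) and induction on the length, $\dim D^\vee_\xi$ is additive on smooth representations of finite length with generic constituents. These representations need not have a central character themselves.
\end{rem}

\subsection{Nonvanishing}

Each weight in the socle gives a functional on $\pi^\vee$ with values in $k[X]/X^{\rho-1}$. By \eqref{size}, this precision is enough to detect true solutions.

\begin{proof}[Proof of Theorem \ref{Bthm}]
Write $\soc_K\pi=\bigoplus_{i=1}^n\sigma_i$. We show that $\dim_k\V^1(\pi)\geq n$.

A generic weight with parameters $r_j$ is isomorphic to $A^+/(x_j^{r_j+1})_j$ as an $A^+$-module. Through $\ell$ it surjects onto $k[X]/X^{\rho-1}$. Applying this to the $\sigma_i^\vee$, we get an $A^+$-linear surjection
\[
(\omega_1,\dots,\omega_n)\colon M\to\pi^\vee\to\bigoplus_i\sigma_i^\vee\to(k[X]/X^{\rho-1})^n .
\]
It kills $Q$, $\fn M$ and $\fa^{\rho-1}M$, hence also $F^{\rho-1}M$. Define $A$-linear maps $\lambda_i\colon\cD_1=\bigoplus_eAe\to k\bg X\jg$ by lifting the values $\omega_i(e)$ to $k\bs X\js$. Through $\pr_1$ we regard them as elements of $C_k\otimes_k\V^1(\Omega)\subset\W(\Omega)$. Since $M=\bigoplus_eA^+e+F^{\rho-1}M$ and $v(\pr_1)\geq0$, we have $\lambda_i\equiv\omega_i\pmod{X^{\rho-1}}$ on $M$. So every $\lambda=\sum c_i\lambda_i$ with $c_i\in C_k$ and $\min v(c_i)=2-\rho$ satisfies
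\begin{equation}\label{approx}
v(\lambda)=2-\rho\qquad\text{and}\qquad v(\lambda|_Q)\geq1 .
\end{equation}

Suppose that $\dim_k\V^1(\pi)<n$. Let $\nu_1,\dots,\nu_r$ be a basis of a complement of $\V^1(\pi)$ in $\V^1(\Omega)$. Then we can choose $\lambda$ as above of the form $\sum d_j\nu_j$, with $d_j\in C_k$. By \eqref{approx}, the restrictions of $\Phi^m\lambda=\sum\varphi^m(d_j)\nu_j$ to $Q$ tend to $0$. The $\nu_j|_Q$ are linearly independent over $k$ in $\V(\Omega/\pi)$, hence over $C_k$ in $\W(\Omega/\pi)$. So $v(d_j)>0$ for all $j$. Now \eqref{size} and \eqref{cm} give $v(\lambda)>-b_1>2-\rho$. This contradicts \eqref{approx}.

For the faithfulness, let $\pi_1\to\pi_2$ be a nonzero map of generic representations. Its image $\pi_3$ is generic and nonzero, so $\V(\pi_3)\neq0$. The map $\V(\pi_1)\to\V(\pi_3)$ is surjective by the proof of Theorem \ref{A}, and $\V(\pi_3)\to\V(\pi_2)$ is injective. So the induced map on $\V$, and therefore on $D^\vee_\xi$, is nonzero.
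\end{proof}

\begin{rem}
The module $D_A(\pi)$ of \cite{BHHMS2} is the completion of $\pi^\vee[1/\mathbf x]$ for the $\fm$-adic filtration. By \eqref{compare} it maps onto $\cD_1/\cQ_1$, which has rank at least $n$. Thus $D_A(\pi)\neq0$ for every nonzero generic $\pi$.
\end{rem}

\subsection{Growth and the Gelfand--Kirillov dimension}

Let $\mathcal G:=\gr M/\gr Q$ be the graded module of $\pi^\vee$ for the quotient filtration. Let $\mathsf h(m)$ be the rank over $\gr A$ of the image of $\gr\cD_m$ in $\mathcal G[1/\bar{\mathbf x}]=\gr\hM/\gr\hQ$.

\begin{pro}\label{count}
For all $m\geq1$ we have $\dim_k\V^m(\pi)\leq\mathsf h(m)\leq q\cdot\dim_k\V^{2m}(\pi)$.
\end{pro}
\begin{proof}
If the symbol of $\nu\in\hQ$ lies in $\gr\cD_m$, then $\pr_m\nu$ has the same symbol. Elements with linearly independent symbols are linearly independent. So $\rk\cQ_m\geq\rk\cD_m-\mathsf h(m)$, which is the first inequality.

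For the second we extend $s^{-1}$ to $\hM$. Let $\psi\colon A\to A$ be the additive map with $\psi(\varphi(a)b)=a\psi(b)$, $\psi(1)=1$, and $\psi(u)=0$ for $u\in N_0\setminus N_1$. Define $\psi\colon\hM\to\hM$ as the composite of $\beta$ with $a\otimes\mu\mapsto\psi(a)\mu$. It agrees with $s^{-1}$ on $M$ and satisfies $\psi(\varphi(a)\mu)=a\psi(\mu)$. It preserves $\hQ$ and each $\cK_n$, and induces a left inverse of $\varphi$ on $\cD_n$. By \eqref{pullval},
\begin{equation}\label{psibound}
v(\psi\mu)\geq v(\beta\mu)/p-f\geq v(\mu)/p-f .
\end{equation}

\emph{Step 1.} We claim that every $\mu\in\cQ_n$ with $v(\mu)\geq0$ has a preimage $\nu\in\hQ$ with $v(\nu)\geq-\rho n$.

Lifting finitely many generators of $\gr\cQ_n$, we find a constant $c$ such that each $\mu'\in\cQ_n$ has a preimage of valuation at least $v(\mu')-c$. By \eqref{height}, the element $\varphi^i\mu\in\cQ_n$ has a preimage $\nu_i$ with $v(\nu_i)\geq-p^ib_n-c$. Then $\psi^i\nu_i$ is a preimage of $\mu$. By \eqref{psibound} its valuation is at least $-b_n-c/p^i-2f$. For large $i$ this is at least $-\rho n$, by \eqref{cm}.

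\emph{Step 2.} Put $n:=2m$. Among the $z^\bi e$ with $|\bi|<m$, choose $\mu_1,\dots,\mu_{\mathsf h(m)}$ whose symbols are linearly independent over $\gr A$ in $\mathcal G[1/\bar{\mathbf x}]$. Suppose that $\mathsf h(m)$ exceeds $q\cdot\rk_A\cD_n/\cQ_n$, which is the rank of $\cD_n/\cQ_n$ over $\varphi(A)$. Then there are $a_i\in A$ with $\min v(a_i)=0$ such that
\[
\mu:=\sum_i\varphi(a_i)\,s\mu_i\qquad\text{satisfies}\qquad\pr_n\mu\in\cQ_n .
\]
As $s\mu_i\in M$, we have $v(\mu)\geq0$. By Step 1 we can write $\mu=\nu+\kappa$ with $\nu\in\hQ$, $\kappa\in\cK_n$ and $v(\kappa)\geq-\rho n$. Applying $\psi$ gives $\sum a_i\mu_i=\psi\nu+\psi\kappa$. By Thm.\ \ref{filtration} and \eqref{psibound},
\[
v(\psi\kappa)\geq(p-2)\rho n/p-f\geq\rho m .
\]
But $v(\sum a_i\mu_i)<\rho m$. So $\sum a_i\mu_i$ has the same symbol as $\psi\nu\in\hQ$. This contradicts the choice of the $\mu_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
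The algebra $U$ is finite over its central polynomial subalgebra $Z:=k[\bar x_j^p,\bar y_j^p,\bar h_j]$. By \eqref{compare}, the support of $\mathcal G$ in $\operatorname{Spec}Z$ has dimension $\dim_G\pi$. Let $\mathbb K$ be the fraction field of $k[\bar x_0^p,\dots,\bar x_{f-1}^p]$, and let $\mathcal G_{\mathbb K}$ be the base change of $\mathcal G$ to $\mathbb K$. It is a finitely generated module over $\mathbb K[\bar y_j^p,\bar h_j]$.

Grade $U[1/\bar{\mathbf x}]$ by the degree in the $\bar t_i$. Then $\bar y_j^p$ and $\bar h_j$ have degrees $p$ and $1$. The images of the $\gr\cD_m$ therefore span a good filtration of $\mathcal G_{\mathbb K}$, whose $m$th step has dimension $q\,\mathsf h(m)$ over $\mathbb K$. We have $\mathsf h(1)>0$ by the proof of Theorem \ref{Bthm} and Prop.\ \ref{count}. So $\mathcal G_{\mathbb K}\neq0$ and $\mathsf h(m)\asymp m^\delta$, where $\delta$ is the Krull dimension of $\mathcal G_{\mathbb K}$. By Prop.\ \ref{count} and \eqref{twofilt},
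\[
\dim_k\V_n(\pi)\asymp n^\delta .
\]
Here $\delta+f$ is the largest dimension of a component of the support of $\mathcal G$ that dominates $\operatorname{Spec}k[\bar x_j^p]$.

It remains to see that for irreducible $\pi$ all components of the support have the same dimension. This property is unaffected by extension of $k$, so we may work over the original field. The elements of $\pi^\vee$ that generate a $\Lambda$-module of dimension less than $\dim_G\pi$ form a proper closed submodule. It does not change if $\Lambda$ is replaced by the Iwasawa algebra of an open subgroup. Hence it is $G$-stable, and so it is zero. Thus $\pi^\vee$ is pure: all its nonzero submodules have the same dimension.

The ring $\Lambda$ is complete for our filtration, and $\gr\Lambda=U$ is Auslander regular. For both rings the grade of a module is $3f$ minus its dimension. By the purity theorem of Gabber and Kashiwara, in the form given in \cite{Bj} and in Ch.\ III, \S4 of \cite{LvO}, a pure module over such a ring has a good filtration whose graded module is pure. The support of a pure $U$-module in $\operatorname{Spec}Z$ is equidimensional, and the support does not depend on the good filtration. Therefore $\delta=\dim_G\pi-f$.

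Finally, $\V(\pi)=\bigcup_n\V_n(\pi)$ is finite dimensional if and only if $\delta=0$.
\end{proof}

\begin{rem}
For $\pi=\Omega$ the count is exact. If $\soc_K\Omega$ has length $n$, then
\[
\dim_k\V^m(\Omega)=\rk_A\cD_m=2^fn\binom{m+2f-1}{2f}.
\]
This is the Hilbert--Samuel function of a free module of rank $2^fn$ over a power series ring in $2f$ variables, although no action of such a ring on $\Omega$ was assumed.
\end{rem}

\end{document}
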